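\documentclass[11pt, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\R{{\bf R}}
\def\A{{\bf A}}
\def\Sp{\mathrm{Sp}}
\def\GSp{\mathrm{GSp}}
\def\SL{\mathrm{SL}}
\def\GL{\mathrm{GL}}
\def\cM{\mathcal{M}}
\def\cL{\mathcal{L}}
\def\cC{\mathcal{C}}
\def\cJ{\mathcal{J}}
\def\cQ{\mathcal{Q}}
\def\epsilon{\varepsilon}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[A paramodular Rankin--Selberg integral and Siegel cusp forms]{A paramodular Rankin--Selberg integral and the Fourier coefficients of Siegel cusp forms of degree two}
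\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a Siegel cusp form of weight $k$ for $\Sp_4(\Z)$. Using a Rankin--Selberg integral on paramodular groups, we show that the $m$-th Fourier--Jacobi coefficient of $F$ has squared Petersson norm $O(m^{k-3/4+\epsilon})$, and that the bound conjectured by Kohnen holds on average over the first $h^{1/4}$ multiples of any integer $h$. It follows that the Fourier coefficients of $F$ are $O(\det(T)^{k/2-7/16+\epsilon})$. This improves the savings $13/36$ of Kohnen and $5/12$ of Wang and Yi.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The size of the Fourier coefficients of a cusp form is one of the oldest questions in the theory of automorphic forms. For elliptic modular forms these coefficients are Hecke eigenvalues, and Deligne's theorem gives the answer. For a Siegel cusp form $F$ of degree two and weight $k$, the coefficients $a(T)$ are not determined in this way, and much less is known. Hecke's argument gives $a(T)\ll\det(T)^{k/2}$. A conjecture of Resnikoff and Salda\~na \cite{RS} predicts that one can save $3/4$ in this exponent, provided that Saito--Kurokawa lifts are excluded. Kitaoka \cite{Kitaoka} obtained the saving $1/4$ and Kohnen \cite{Kohnen1,Kohnen2} the saving $13/36$. Assing \cite{Assing} refined Kohnen's estimate for fundamental $T$ with small minimum, and Wang and Yi \cite{WangYi} recently reached the saving $5/12$ for all $T$. The last three results pass through the Petersson norms of the Fourier--Jacobi coefficients of $F$, for which Kohnen has conjectured an analogue of Deligne's bound. In this article, we estimate these norms by raising the level of $F$ and integrating its square against a theta series on a paramodular group. This proves Kohnen's conjecture on average over short sequences of multiples, and gives the saving $7/16$.
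\\

To state the results, let $F$ be a cusp form of weight $k$ for $\Sp_4(\Z)$, let $\phi_m$ be its Fourier--Jacobi coefficient of index $m$, and put
\[ b(m):=m^{1-k}\|\phi_m\|^2 .\]
By the work of Kohnen and Skoruppa \cite{KohnenSkoruppa}, $b(m)$ is bounded on average. Kohnen's conjecture (\textit{cf}. \cite{KohnenSengupta}) asserts that $b(m)\ll m^{\epsilon}$. It is known for Saito--Kurokawa lifts, and for general $F$ Kohnen proved that $b(m)\ll m^{5/9+\epsilon}$. Our main result is the following.

\begin{theorem}\label{main1}
For all integers $h\geq1$, all $Y\geq 1$ and all $\epsilon>0$,
\[ \sum_{x\leq Y} b(xh)\ll_{F,\epsilon} (hY)^{\epsilon}\,(Y+h^{1/4}). \]
In particular, $\|\phi_m\|^2\ll_{F,\epsilon} m^{k-3/4+\epsilon}$ for every $m\geq1$.
\end{theorem}

The theorem says more when $m$ factors, because it gives $b(m)\ll m^{\epsilon}(m/h+h^{1/4})$ for every divisor $h$ of $m$. For instance, $b(m)\ll m^{1/5+\epsilon}$ along the powers of a fixed prime. The pointwise conjecture $b(m)\ll m^\epsilon$ is not proved here and remains open.

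Let $\min(T)$ denote the least positive integer represented by $T$. By an inequality of Kohnen, an estimate $b(m)\ll m^{\theta+\epsilon}$ yields the saving $1/2-\theta/4$ for $a(T)$. The saving of Wang and Yi thus corresponds to $\theta=1/3$, while Theorem \ref{main1} gives the following.

\begin{theorem}\label{main2}
For every positive definite half-integral matrix $T$,
\[ a(T)\ll_{F,\epsilon}\min(T)^{1/8}\det(T)^{\frac{k-1}{2}+\epsilon}\ll \det(T)^{\frac k2-\frac{7}{16}+\epsilon}. \]
\end{theorem}

Here is the argument when $h=p$ is prime. Adding $p+1$ translates of $F$ gives a paramodular form of level $p$. At one of its cusps the Fourier--Jacobi coefficients are essentially the $\phi_{xp}$. At the other they are obtained from the $\phi_x$ by a Hecke operator, and Deligne's bound controls their norms. Poisson summation in the theta series exchanges the two cusps, which leads to $\sum_{x\asymp X}b(xp)\ll (pX)^\epsilon(X+p^{1/2}/X)$. On the other hand, the Hecke operators at the primes $x$ show that this sum is essentially at least $b(p)$, and we take $X=p^{1/4}$. For composite $h$ there are additional terms of lower level, which we absorb by an induction on the exponent.

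Several ingredients come from elsewhere. In level one, our integral and the use of Poisson summation are due to Kohnen and Skoruppa \cite{KohnenSkoruppa}. Paramodular versions of their convolution appear in the work of Krieg and Raum \cite{KriegRaum} on its character twists. The device of bounding one term through a sum over multiples goes back to Iwaniec \cite{Iwaniec} and to Duke and Iwaniec \cite{DukeIwaniec}. The exchange of a level for a Hecke operator is analogous to the spectral reciprocity of Blomer and Khan \cite{BlomerKhan}.

\section{Lattices and Jacobi forms}

Implied constants may depend on $F$ and $\epsilon$, and the value of $\epsilon$ may change from line to line. We use the divisor bound without comment. For an integer $d\geq1$, we put $\Q_d=\prod_{p|d}\Q_p$ and $\Z_d=\prod_{p|d}\Z_p$. We denote by $\psi_d$ the continuous character of $\Q_d$ which equals $e^{2\pi ix}$ on $\Z[1/d]$. Integrals over $\Z_d^\times$ are taken with respect to the Haar measure of mass one.

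\subsection{Groups}
\subsubsection{Definitions}
Let $e_1,\dots,e_4$ be the standard basis of the lattice of row vectors $L=\Z^4$, and let $x_i$ denote the coordinates of a vector $x$. We use the symplectic form
\[\langle x,x'\rangle=x_1x_3'+x_2x_4'-x_3x_1'-x_4x_2'.\]
Put $G=\Sp_4(\R)$ and $\Gamma=\Sp_4(\Z)$. The Jacobi group $J$ is the stabilizer of $e_4$ in $\Sp_4$, and $\Gamma^J=J(\Z)$. We have $J=\SL_2\ltimes U$, where $\SL_2$ acts on the span of $e_1,e_3$, and the Heisenberg group $U$ consists of the maps
\begin{equation}\label{heis}
x\mapsto x+x_2w+(\langle x,w\rangle+\zeta x_2)e_4,
\end{equation}
with $w$ in the span of $e_1,e_3$ and $\zeta$ a scalar. For $s\in\Q_{>0}$ and a symmetric $2\times2$ matrix $S$, we write
\[ a_s=\mathrm{diag}(1,s^{-1},1,s),\qquad n(S)=\smat{1_2}{S}{}{1_2}. \]
An element $\gamma=\smat ABCD\in\GSp_4(\R)$ with similitude $\nu>0$ acts on functions on the Siegel upper half-space by $(F|\gamma)(Z)=\nu^k\det(CZ+D)^{-k}F(\gamma Z)$.

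\subsubsection{Lattices}\label{lattices}
Let $M^\vee$ denote the dual of a lattice $M\subset\Q^4$. If $M^\vee$ is a scalar multiple of $M$, then $M=L\gamma$ for some $\gamma\in\GSp_4(\Q)$ with positive similitude, and the coset $\Gamma\gamma$ is unique. We may thus define
\[ F_M:=F|\gamma,\qquad f_M(g):=(F_M|g)(i1_2)\quad(g\in G),\qquad f:=f_L. \]

Let $\cM_d$ be the set of self-dual lattices $M$ for which $L/(L\cap M)$ is cyclic of order $d$. For such $M$, there is a vector $v\in L$, primitive modulo $d$, with $L\cap M=\{x\in L: d\mid\langle x,v\rangle\}$. By duality $L+M=L+\Z v/d$, so we may choose $v$ with $v/d\in M$. Then
\begin{equation}\label{Mv}
M=\{x\in L: d\mid \langle x,v\rangle\}+\Z\, v/d .
\end{equation}
Since $\Sp_4(\Z_p)$ is transitive on primitive vectors, strong approximation shows that $\cM_d$ is the $\Gamma$-orbit of $La_d$. It has $O(d^{4+\epsilon})$ elements.

\subsection{Jacobi forms}
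\subsubsection{Norms}
Write $Z=\smat{\tau}{z}{z}{\tau'}$. For $n\in\Q_{>0}$, let $\cJ_n$ be the space of holomorphic Jacobi cusp forms of weight $k$ and index $n$ for congruence subgroups of $J(\Q)$. We regard them as functions of $Z$ by including the factor $e^{2\pi in\tau'}$. Thus $F=\sum_n\phi_n$, and we write $F_M=\sum_n\phi_{M,n}$. We set $\phi_n=0$ and $b(n)=0$ when $n\notin\Z$.

We normalize the Petersson product $(\,,\,)$ on $\cJ_n$ so that it does not depend on the congruence subgroup. By strong approximation, the action of $J(\Q)$ extends to a smooth unitary action of $J(\A_f)$, which we denote in the same way. It is convenient to put $(\phi,\phi')_*=n^{2-k}(\phi,\phi')$. Since $(\phi|a_s)(\tau,z,\tau')=s^{-k}\phi(\tau,z/s,\tau'/s^2)$, the element $a_s$ maps $\cJ_{ns^2}$ to $\cJ_n$, and
\begin{equation}\label{norms}
\|\phi_n\|_*^2=n\,b(n),\qquad \|\phi|a_s\|_*=s^{-2}\|\phi\|_* .
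\end{equation}

For $S$ with entries in $\Q_d$, the operator $n(S)$ multiplies the Fourier coefficient at $T$ by $\psi_d(\mathrm{tr}\,TS)$. These operators are unitary and commute with each other. Decomposing $\phi$ into joint eigenvectors, we see that for every compactly supported measure $dS$,
\begin{equation}\label{multiplier}
\Big\|\int\phi|n(S)\,dS\Big\|\leq\|\phi\|\cdot\sup_T\Big|\int\psi_d(\mathrm{tr}\,TS)\,dS\Big|,
\end{equation}
where $T$ runs over the matrices which occur in the Fourier expansion of $\phi$.

\subsubsection{Matrix coefficients}
Let $\Xi$ be the Harish-Chandra function of $\SL_2(\Q_d)$. It is a product of local factors, and $\Xi_p(g)\leq(2j+1)p^{-j}$ if $p^j$ is the least common denominator of the entries of $g$.

\begin{lemma}\label{herz}
Let $g\in\SL_2(\Q_d)$, and let $E$ be the operator on $\cJ_n$ defined by a compactly supported measure on $U(\Q_d)$. If $\phi,\phi'\in\cJ_n$ are fixed by $\SL_2(\Z)$, then
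\[ |((E\phi')|g,\phi)|\leq\Xi(g)\,\|E\|\,\|\phi'\|\,\|\phi\|. \]
\end{lemma}

\begin{proof}
The theta decomposition identifies $\cJ_n$ unitarily with $\sigma\otimes\omega$, where $\omega$ is the Weil representation attached to $n$ and $\sigma$ is a space of holomorphic cusp forms of weight $k-1/2$ (\textit{cf}. \cite[\S5]{EZ} and \cite[Chapter 7]{BerndtSchmidt}). The Heisenberg group acts on $\omega$ alone, and the metaplectic cover $\widetilde H$ of $\SL_2(\Q_d)$ acts on both factors. We may assume that $F\neq0$, so $k\geq10$ and $\sigma$ contains no unary theta series. By Waldspurger \cite{Wald1,Wald2}, the local components of $\sigma$ are theta lifts of those of holomorphic cusp forms of weight $2k-2$, or of their Jacquet--Langlands transfers, and this lift preserves temperedness. Hence $\sigma$ is a tempered representation of $\widetilde H$, by the theorems of Deligne \cite{Deligne} and Carayol \cite{Carayol}.

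The rest is Herz's majorization, as in \cite{CHH}. Let $\widetilde K\subset\widetilde H$ be the preimage of $\SL_2(\Z_d)$. There is a finite dimensional $\widetilde K$-stable subspace $V\subset\omega$ such that $\phi$ and $\phi'$ are $\widetilde K$-fixed vectors of $\sigma\otimes V$. Let $\Pi$ be the projection onto the $\widetilde K$-fixed vectors. It suffices to show that
\[\|\Pi(\sigma(g)\otimes A)\Pi\|\leq\Xi(g)\|A\|\quad\text{for all }A\in\mathrm{End}(V).\]
The operator on the left is the image of an element of $C_c(\widetilde H)\otimes\mathrm{End}(V)$. As $\sigma$ is weakly contained in the right regular representation, we may replace $\sigma$ by the latter. If $\xi,\xi'\in L^2(\widetilde H,V)$ are $\widetilde K$-fixed, then $\|\xi(x)\|$ and $\|\xi'(x)\|$ are right $\widetilde K$-invariant functions of $x$. By \cite[Theorem 2]{CHH}, the corresponding matrix coefficient is at most
\[ \|A\|\int_{\widetilde H}\|\xi'(xg)\|\,\|\xi(x)\|\,dx\leq\|A\|\,\Xi(g)\,\|\xi'\|\,\|\xi\|. \qedhere\]
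\end{proof}

\subsection{Hecke eigenvalues}\label{hecke}
It suffices to prove Theorem \ref{main1} for Hecke eigenforms. By \cite[Theorem 1]{KohnenSkoruppa} and Landau's theorem, the series $\sum\|\phi_n\|^2n^{-s}$ converges for $\mathrm{Re}(s)>k$. Hence
\begin{equation}\label{average}
\sum_{n\leq R}b(n)\ll R^{1+\epsilon}.
\end{equation}
If $F$ is the Saito--Kurokawa lift of an eigenform $f_0$ of weight $2k-2$, then by \cite[Theorem 2]{KohnenSkoruppa} this series is a constant multiple of
\[\zeta(s-k+1)\zeta(s-k+2)L(s,f_0)/\zeta(2s-2k+4).\]
In that case $b(m)\ll m^\epsilon$, and Theorem \ref{main1} holds.

From now on, $F$ is an eigenform which is not a Saito--Kurokawa lift. Define $\lambda(p)$ and $\lambda'(d)$ by
\[ \sum_{\substack{pL\subset M\subset L\\ M/pL\text{ Lagrangian}}}F_M=p^{3/2}\lambda(p)F,\qquad \sum_{M\in\cM_d}F_M=\lambda'(d)F. \]
By Weissauer \cite{Weissauer}, the representation generated by $F$ is tempered at every prime. The Harish-Chandra function of $\Sp_4$ is $O(d^{-2+\epsilon})$ at $a_d$, so
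\begin{equation}\label{ramanujan}
|\lambda(p)|\leq4,\qquad\lambda'(d)\ll d^{2+\epsilon}.
\end{equation}
By Pitale, Saha and Schmidt \cite{PSS}, the real numbers $\lambda(p)$ are the Hecke eigenvalues of a cuspidal automorphic representation of $\GL_4$. Its Rankin--Selberg square has a simple pole at $s=1$, and no other pole or zero on $\mathrm{Re}(s)=1$ (\textit{cf}. \cite{JS,Shahidi}). Together with temperedness, this gives the prime number theorem
\begin{equation}\label{pnt}
\sum_{p\leq R}\lambda(p)^2\sim R/\log R.
\end{equation}

\section{The paramodular Rankin--Selberg integral}

\subsection{The integral and its unfolding}

For $m\geq1$, let
\[\Lambda_m=\Z e_1+m\Z e_2+\Z e_3+\Z e_4.\]
Its stabilizer $\Gamma_m$ in $\Sp_4(\Q)$ is a paramodular group of level $m$. Its $\Gamma$-orbit $\cL_m$ consists of the lattices $\Lambda=\{x\in L:m\mid\langle x,v\rangle\}$ with $v\in\mathbf P^3(\Z/m\Z)$. For such a lattice, $m\Lambda^\vee=\Z v+mL$ and $\Lambda^\vee/\Lambda\simeq(\Z/m\Z)^2$. Let $\cC(\Lambda)$ be the set of self-dual lattices $M\supset\Lambda$ with $M/\Lambda$ cyclic. The group $\Gamma_m$ acts on $\Lambda_m^\vee/\Lambda_m$ through all of $\SL_2(\Z/m\Z)$, so $\cC(\Lambda_m)$ is the $\Gamma_m$-orbit of $L$.

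We consider the cusp form for $\Gamma_m$ given by
\[ F^{(m)}:=\sum_{M\in\cC(\Lambda_m)}F_M=\sum_{x\geq1}\phi^{(m)}_{xm},\]
and denote by $f^{(m)}$ the corresponding function on $G$. For $N>0$, put $\Phi_N(v)=e^{-\pi|v|^2/N}$ and define
\[ P_m(N):=\int_{\Gamma_m\backslash G}|f^{(m)}(g)|^2\sum_{0\neq v\in m\Lambda_m^\vee}\Phi_N(vg)\,dg. \]
This integral and those below converge absolutely, because cusp forms decay rapidly.

If $g(i1_2)=Z$, then $|e_4g|^2=\mathrm{Im}(\tau)/\det\mathrm{Im}(Z)$. We use the inverse $t$ of this quantity as a coordinate in place of $\mathrm{Im}(\tau')$. With a suitable Haar measure, any two $\Gamma^J$-invariant cusp forms $\sum\phi'_n$ and $\sum\phi''_n$ then satisfy
\begin{equation}\label{klingen}
\int_{\Gamma^J\backslash G}\Phi_N(e_4g)f'(g)\overline{f''(g)}\,dg=\sum_{n\geq1}(\phi'_n,\phi''_n)_*\,W(n/N),
\end{equation}
where $W(x)=\int_0^\infty e^{-\pi x/t-4\pi t}\,t^{k-3}dt$. The function $W$ is positive and decreasing on $[0,\infty)$, and it decays rapidly.

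\begin{proposition}\label{lower}
For $m\geq 1$ and $X\geq1$, we have
\[ \sum_{x\leq X}x\,b(xm)\ll m^\epsilon\max_{\substack{qm'|m\\ q\leq X}}\ \frac{q}{m'^2}\,P_{m'}(m'X/q). \]
\end{proposition}

\begin{proof}
The group $\Gamma_m\cap J(\Q)$ is generated by $\Gamma^J$ and the translation $\tau'\mapsto\tau'+1/m$, so it contains $\Gamma^J$ with index $m$. We keep only the orbit of $v=e_4$ in the definition of $P_m$. By \eqref{klingen},
\begin{equation}\label{positivity}
\sum_{x\leq X}\|\phi^{(m)}_{xm}\|_*^2\ll m\,P_m(mX).
\end{equation}

To recover $\phi_{xm}$, we compute in two ways the sum $\widetilde F^{(m)}$ of the $F_M$ over all self-dual $M\supset\Lambda_m$. These lattices correspond to the subgroups of order $m$ of $\Lambda_m^\vee/\Lambda_m$. They are the lattices $La_{1/q}\,n(\mathrm{diag}(0,\beta/mq))$ with $q\mid m$ and $\beta$ modulo $m/q$. Summing over $\beta$, we find that the term of index $xm$ in $\widetilde F^{(m)}$ is
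\[ \sum_{q|(x,m)}\frac mq\,\phi_{xm/q^2}\big|a_{1/q}. \]
On the other hand, $M/\Lambda_m\simeq\Z/j\Z\times\Z/(m/j)\Z$ for a unique $j$ with $j^2\mid m$. The preimage of the $j$-torsion of $\Lambda_m^\vee/\Lambda_m$ is $\Lambda_{m/j^2}a_{1/j}$, so the lattices with a given $j$ form the set $\cC(\Lambda_{m/j^2})a_{1/j}$. Hence $\widetilde F^{(m)}=\sum_{j^2|m}F^{(m/j^2)}|a_{1/j}$. M\"obius inversion now gives
\[ m\,\phi_{xm}=\sum_{q|(x,m)}\mu(q)\sum_{qj^2|m}\phi^{(m')}_{m'x/q}\big|a_{1/qj},\qquad m'=\frac{m}{qj^2}. \]
By \eqref{norms}, \eqref{positivity} and the Cauchy--Schwarz inequality,
\[ m^3\sum_{x\leq X}x\,b(xm)\ll m^\epsilon\max_{q\leq X,\,j}\ (qj)^4\,m'\,P_{m'}(m'X/q). \]
The result follows, since $(qj)^4m'^3\leq qm^3$.
\end{proof}

We now bring the integral down to level one. For a self-dual lattice $M$ and $v\in L$, let
\begin{align*}
\kappa(M,v)&=\#\{\Lambda\in\cL_m:\ M\in\cC(\Lambda),\ v\in m\Lambda^\vee\},\\
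\kappa^*(M,v)&=\#\{\Lambda\in\cL_m:\ M\in\cC(\Lambda),\ v\in\Lambda\}.
\end{align*}
Both vanish unless $M\in\cM_d$ for some $d\mid m$. Unfolding $\overline{f^{(m)}}$ to $(\Gamma\cap\Gamma_m)\backslash G$ and then collapsing to $\Gamma\backslash G$, we get $P_m(N)=\sum_{d|m}P_{m,d}(N)$, with
\begin{equation}\label{Pmd}
P_{m,d}(N):=\int_{\Gamma\backslash G}\overline{f(g)}\sum_{M\in\cM_d}f_M(g)\sum_{0\neq v\in L}\kappa(M,v)\Phi_N(vg)\,dg.
\end{equation}

Let $\cQ\subset\GSp_4(\widehat\Z)$ be the stabilizer of the line $\widehat\Z e_4$. It acts on the finite set $\cM_d$. We put
\[ I(M,N):=\sum_{n=1}^\infty(\phi_{M,n},\phi_n)_*\,W(n/N), \]
and let $I^\flat(M,N)$ be the mean value of $I(\cdot,N)$ over the $\cQ$-orbit of $M$.

\begin{proposition}\label{unfolding}
We have
\[ P_{m,d}(N)=\sum_{t\geq1}\ \sum_{M\in\cM_d}\kappa(M,te_4)\,I^\flat(M,N/t^2). \]
The same identity holds if $\kappa$ is replaced by $\kappa^*$, both here and in \eqref{Pmd}.
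\end{proposition}

\begin{proof}
The orbits of $\Gamma$ on $L-\{0\}$ are represented by the vectors $te_4$, each with stabilizer $\Gamma^J$. Formula \eqref{klingen} gives the identity with $I$ in place of $I^\flat$. We may pass to $I^\flat$ because $\kappa(\cdot,te_4)$ and $\kappa^*(\cdot,te_4)$ are $\cQ$-invariant.
\end{proof}

Our estimates for $P_{m,d}$ depend on what is already known about $b(n)$, so we make the following definition.

\begin{definition}
For $0<\theta\leq1$, we say that $(H_\theta)$ holds if $\sum_{x\leq Y}b(xh)\ll(hY)^\epsilon(Y+h^\theta)$ for all integers $h\geq 1$, all $Y\geq1$ and all $\epsilon>0$.
\end{definition}

In the rest of this section, $A\preccurlyeq B$ means that $|A|\ll(mN)^\epsilon B$.

\begin{theorem}\label{twobounds}
Let $d\mid m$ and $N\geq1$.
\begin{enumerate}
\item If $(H_\theta)$ holds, then $P_{m,d}(N)\preccurlyeq N^2+m\,d^{\theta}N$.
\item We have $P_{m,d}(N)\preccurlyeq N^2+m^4d^{-1-\delta}$ with $\delta=0$. If $(H_\theta)$ holds, the same is true with $\delta=\min(1/2,1-\theta)$.
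\end{enumerate}
\end{theorem}

The two parts are proved in \S\ref{direct} and \S\ref{dual}. Inserting them into Proposition \ref{lower}, we obtain the following.

\begin{corollary}\label{recursion}
For all $m,X\geq1$, we have $\sum_{x\leq X}x\,b(xm)\ll(mX)^\epsilon(X^2+m^2)$. If $(H_\theta)$ holds and $\delta=\min(1/2,1-\theta)$, then
\[ \sum_{x\leq X}x\,b(xm)\ll(mX)^\epsilon\Big(X^2+\max_{d|m}\ \min\big(d^\theta X,\ m^2d^{-1-\delta}\big)\Big). \]
\end{corollary}

\subsection{The orbit computation}

Fix $d$. By a \emph{type} we mean a pair $(u,c)$ of positive integers with $u\mid d$ and $u\mid c\mid ud$. There are $O(d^\epsilon)$ types. Given a type and $\alpha,\beta\in\Z_d^\times$, we put
\[ s=d/c,\qquad r=d/u,\qquad S_{\alpha,\beta}=\frac{\alpha}{c}\begin{pmatrix}u^2&u\beta\\u\beta&\beta^2\end{pmatrix}. \]
Note that $r$ is an integer and an integral multiple of $s$, while $s$ need not be an integer.

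\begin{lemma}\label{orbits}
One can attach a type to each $M\in\cM_d$ so that the following hold.
\begin{enumerate}
\item There are $O(d^{4+\epsilon}u^{-2}c^{-1})$ lattices of type $(u,c)$.
\item A lattice $M$ of type $(u,c)$ lies in the $\cQ$-orbit of $La_s\,n(S_{1,1})$.
\item For such $M$ and $t\in\Z$, we have $te_4\in M$ if and only if $t\in s\Z$, and $te_4\in d(L+M)$ if and only if $r\mid t$.
\end{enumerate}
\end{lemma}

\begin{proof}
All three statements are local. We work over $\Z_p$, with $d$ a power of $p$, and take greatest common divisors to be powers of $p$. Write $M$ as in \eqref{Mv} with $v$ primitive, and put
\[ u=\gcd(d,v_1,v_2,v_3),\qquad c=\gcd(ud,v_2). \]
The other possible choices of $v$ are the unit multiples of $v+dx$ with $x\in L\cap M$. They give the same $u$. If $u>1$, then $v_4$ is a unit and $0\equiv\langle x,v\rangle\equiv x_2v_4\pmod u$, so $u\mid x_2$. Hence they also give the same $c$. By \eqref{heis}, the pair $(u,c)$ is unchanged by $J(\Z_p)$.

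The map $v\mapsto M$ is $\Sp_4(\Z_p)$-equivariant, so it sends the uniform measure on primitive vectors to the uniform measure on $\cM_d$. The conditions $u\mid v_1$, $u\mid v_3$, $c\mid v_2$ hold for a proportion at most $2u^{-2}c^{-1}$ of the primitive vectors. This proves (1).

For (2), we normalize $v$ in four steps. Write $\bar v=v_1e_1+v_3e_3$.
\begin{itemize}
\item Applying a map \eqref{heis}, we make $v_4$ a unit. For $w\in\Z_pe_1+\Z_pe_3$, the vector $x(w)=w-v_4^{-1}\langle w,v\rangle e_2$ is then orthogonal to $v$, so it lies in $L\cap M$.
\item Suppose that $pu\mid\bar v$. If $v_2\in u\Z_p^\times$, we apply \eqref{heis} with $w=e_1$ and $\zeta=0$. Otherwise $u=d$, and we replace $v$ by $v+d\,x(e_1)$. In either case $v_4$ remains a unit, and $\bar v/u$ becomes primitive.
\item Suppose that $pc\mid v_2$, so that $c=ud$. We choose $w$ with $\langle w,v\rangle=u$ and replace $v$ by $v+d\,x(w)$. This makes $v_2/c$ a unit. It changes neither $v_4$ nor $\langle w,v\rangle$, so $\bar v/u$ is still primitive.
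\item Applying an element of $\SL_2(\Z_p)$, we make $\bar v=ue_3$.
\end{itemize}
Now $v=v_2e_2+v'$ with $v'=ue_3+v_4e_4$. Put $\alpha=c/(v_2v_4)$ and $\beta=v_4$. Then $n(S_{\alpha,\beta})$ is the map $x\mapsto x+(v_2v_4)^{-1}\langle x,v'\rangle v'$. It sends the basis $e_1,\ (v_2/d)e_2,\ e_3,\ (d/v_2)e_4$ of $La_s$ to
\[ x(e_1)+\frac{ud}{v_2v_4}\cdot\frac vd,\qquad\frac vd,\qquad e_3,\qquad \frac{d^2}{v_2v_4}\cdot\frac vd-\frac d{v_4}e_2-\frac{ud}{v_2v_4}e_3 . \]
These vectors lie in $M$, because $c\mid ud\mid d^2$. As both lattices are self-dual, $M=La_s\,n(S_{\alpha,\beta})$. Finally, the element $\mathrm{diag}(1,\beta^{-1},\alpha,\alpha\beta)$ of $\cQ$ takes $La_s\,n(S_{1,1})$ to $La_s\,n(S_{\alpha,\beta})$. This proves (2).

The conditions in (3) are $\cQ$-invariant, so we may check them on the normal form. The first claim holds because $n(S)$ fixes $e_4$. For the second, recall that $d(L+M)=\Z_pv+dL$. As $v_4$ is a unit, this lattice contains $te_4$ exactly when $d\mid tu$.
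\end{proof}

\subsection{Bounds on a single orbit}

For $h\in\Q_{>0}$ and $R>0$, put
\[ B(h,R):=\sum_{n\in h\Z,\ n>0}n\,b(n)\,W(n/R). \]

\begin{lemma}\label{masses}
Let $R>0$. If $(H_\theta)$ holds and $h$ is an integer, then
\[B(h,R)\ll R^\epsilon(R^2/h+Rh^\theta).\]
With $\delta$ as in Theorem \ref{twobounds}(2), we have $B(h,R)\ll R^{2+\epsilon}h^{-\delta}$ for every $h\in\Q_{>0}$.
\end{lemma}

\begin{proof}
Let $h$ be an integer and assume $(H_\theta)$. The sum of $n\,b(n)$ over the multiples $n\leq R$ of $h$ vanishes if $R<h$. Otherwise it is $\ll R^\epsilon(R^2/h+Rh^\theta)\ll R^{2+\epsilon}h^{\theta-1}$. Partial summation gives both bounds. A rational $h$ may be replaced by its numerator, which is at least $h$. The case $\delta=0$ follows from \eqref{average}.
\end{proof}

\begin{proposition}\label{orbitbound}
Let $M\in\cM_d$ have type $(u,c)$, and put
\[D(h,R)=s^{-2}B(h,R)^{1/2}B(hs^2,Rs^2)^{1/2}.\]
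Then
\begin{align}
I^\flat(M,R)&\ll d^\epsilon\sum_{h|u}\frac hu\,D(h,R),\label{first}\\
I^\flat(M,R)&\ll d^\epsilon\,\frac{u^2}{c}\sum_{h|c}\Big(\frac hc\Big)^{1/2}D(h,R).\label{second}
\end{align}
\end{proposition}

\begin{proof}
The function $I(\cdot,R)$ is invariant under $\Gamma^J$, hence under $J(\widehat\Z)$. Moreover, $\cQ$ is the product of its diagonal subgroup and the normal subgroup $J(\widehat\Z)$. By Lemma \ref{orbits}(2), we get $I^\flat(M,R)=\sum_{n\geq1}z_nW(n/R)$, where
\[ z_n=\int_{\Z_d^\times}\int_{\Z_d^\times}\big(\phi'_n|n(S_{\alpha,\beta}),\,\phi_n\big)_*\,d\alpha\,d\beta,\qquad\phi'_n=\phi_{ns^2}|a_s. \]
We claim that
\begin{equation}\label{zn}
z_n\ll d^\epsilon\,\|\phi'_n\|_*\|\phi_n\|_*\,\min\Big(\frac{(n,u)}{u},\ \frac{u^2}{c}\cdot\frac{(n,c)^{1/2}}{c^{1/2}}\Big).
\end{equation}
The proposition follows from this, since \eqref{norms} and the Cauchy--Schwarz inequality give
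\[\sum_{n\in h\Z}\|\phi'_n\|_*\|\phi_n\|_*W(n/R)\leq D(h,R).\]

For the first bound in \eqref{zn}, we fix $\beta$ and move $n(S_{\alpha,\beta})$ over to $\phi_n$. A matrix $T=\smat{l}{l'/2}{l'/2}{n}$ which occurs in $\phi_n$ has $l,l'\in\Z$. We have $\mathrm{tr}\,TS_{\alpha,\beta}=\alpha x/c$, with
\[x=lu^2+l'u\beta+n\beta^2\equiv n\beta^2\pmod u.\]
The integral of $\psi_d(-\alpha x/c)$ over $\alpha$ is a normalized Ramanujan sum, so it is $\ll c^\epsilon(x,c)/c$. As $u\mid c$, we have $(x,c)/c\leq(x,u)/u=(n,u)/u$. We conclude by \eqref{multiplier}.

For the second bound, we fix $\alpha$ and factor $n(S_{\alpha,\beta})=n(S')g$, with
\[ S'=\frac\alpha c\begin{pmatrix}0&u\beta\\u\beta&\beta^2\end{pmatrix},\qquad g=n(\mathrm{diag}(\alpha u^2/c,0)). \]
Here $n(S')\in U(\Q_d)$, $g\in\SL_2(\Q_d)$, and $\Xi(g)\ll d^\epsilon u^2/c$. Let $E$ be the integral of $n(S')$ over $\beta$. By \eqref{multiplier},
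\[ \|E\|\leq\sup_{l'\in\Q}\Big|\int_{\Z_d^\times}\psi_d\big(\alpha(n\beta^2+l'u\beta)/c\big)\,d\beta\Big|. \]
For any $A\in\Q_p^\times$ and $A'\in\Q_p$, the integral of $\psi_p(A\beta^2+A'\beta)$ over $\Z_p$ is at most $|2A|_p^{-1/2}$ in absolute value, as one sees by squaring it. By rescaling, the same holds for the integral over $p\Z_p$. Hence $\|E\|\ll d^\epsilon(n,c)^{1/2}c^{-1/2}$. Both $\phi_n$ and $\phi_n'$ are fixed by $\SL_2(\Z)$, because $a_s$ commutes with $\SL_2$. Lemma \ref{herz} now gives the second bound.
\end{proof}

\subsection{The direct estimate}\label{direct}

\begin{proof}[Proof of Theorem \ref{twobounds}(1)]
Put $y=m/d$. We first bound $\kappa(M,te_4)$ for $M\in\cM_d$. Let $\Lambda$ be a lattice counted by it, corresponding to $v\in\mathbf P^3(\Z/m\Z)$, and let $t_1=(t,y)$. The inclusion $\Lambda\subset L\cap M$ determines $v$ modulo $d$, and the condition $te_4\in\Z v+mL$ determines $v$ modulo $m/(t,m)$. So $v$ is determined modulo $m/t_1$, and $\kappa(M,te_4)\preccurlyeq t_1^3$. Moreover,
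\[ (t/t_1)e_4\in\Z v+(m/t_1)L\subset\Z v+dL=d(L+M). \]
By Lemma \ref{orbits}(3), we have $t=t_1t_2r$ for some integer $t_2$.

Put $N_1=N/(t_1t_2)^2$ and $R=N_1/r^2$. Since $d^4u^{-2}c^{-1}=d\,r^2s$, Proposition \ref{unfolding}, Lemma \ref{orbits}(1) and \eqref{first} give
\[ P_{m,d}(N)\preccurlyeq\sum_{t_1|y}t_1^3\sum_{t_2\geq1}\ \sum_{(u,c)}\ \sum_{h|u}r^3s\,h\,D(h,R). \]
Let $\Delta=d^{1+\theta}/N_1$, so that $h^{1+\theta}/R\leq r^{1-\theta}\Delta$. The numerator $h'$ of $hs^2$ satisfies $hs^2\leq h'\leq hr^2$. Therefore Lemma \ref{masses} gives
\begin{align*}
B(h,R)&\preccurlyeq\frac{R^2}{h}\,(1+r^{1-\theta}\Delta),\\
B(hs^2,Rs^2)&\preccurlyeq\frac{R^2s^4}{h'}+Rs^2h'^{\theta}\leq\frac{R^2s^2}{h}\,(1+r^{1+\theta}\Delta).
\end{align*}
As $\theta\leq1$, it follows that
\[r^3s\,h\,D(h,R)\preccurlyeq r^4R^2(1+\Delta)=N_1^2+d^{1+\theta}N_1.\]
Summing over $t_1$ and $t_2$, we get $P_{m,d}(N)\preccurlyeq N^2+y\,d^{1+\theta}N$, as required.
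\end{proof}

\subsection{The estimate after Poisson summation}\label{dual}

\begin{proof}[Proof of Theorem \ref{twobounds}(2)]
Put $y=m/d$ and $N^*=m^2/N$. For $\Lambda\in\cL_m$, the lattice $m\Lambda^\vee$ has covolume $m^3$ and dual $m^{-1}\Lambda$. Hence, for $g\in G$,
\[ \sum_{v\in m\Lambda^\vee}\Phi_N(vg)=\frac{N^2}{m^3}\sum_{v\in\Lambda}\Phi_{N^*}(vg). \]
We insert this into \eqref{Pmd}. The number $\kappa_0=\kappa(M,0)=\kappa^*(M,0)$ is the same for all $M\in\cM_d$. It is at most the number of lifts to $\mathbf P^3(\Z/m\Z)$ of a point of $\mathbf P^3(\Z/d\Z)$, so $\kappa_0\preccurlyeq y^3$. By Proposition \ref{unfolding},
\begin{align*}
P_{m,d}(N)={}&\Big(\frac{N^2}{m^3}-1\Big)\kappa_0\,\lambda'(d)\int_{\Gamma\backslash G}|f(g)|^2dg\\
&+\frac{N^2}{m^3}\sum_{t\geq1}\sum_{M\in\cM_d}\kappa^*(M,te_4)\,I^\flat(M,N^*/t^2).
\end{align*}
By \eqref{ramanujan}, the first line is $\preccurlyeq N^2+m^3/d$, which is acceptable.

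In the second line $\kappa^*(M,te_4)\leq\kappa_0$, and this number vanishes unless $te_4\in M$. By Lemma \ref{orbits}(3), only the types with $s\leq t$ contribute. Put $R=N^*/t^2$, and note that $Rs^2\leq m^2$. Lemma \ref{masses} gives $D(h,R)\preccurlyeq R^2(hs)^{-\delta}$. Since $\delta\leq1/2$, the bound \eqref{second} becomes
\[ I^\flat(M,R)\preccurlyeq\frac{u^2}{c}\,R^2(cs)^{-\delta}=\frac{u^2}{c}\,R^2d^{-\delta}. \]
By Lemma \ref{orbits}(1), the sum of this over the lattices of type $(u,c)$ is
\[\preccurlyeq d^{4-\delta}c^{-2}R^2=d^{2-\delta}s^2R^2\leq d^{2-\delta}(N^*/t)^2.\]
The second line is therefore $\preccurlyeq m^{-3}y^3d^{2-\delta}(NN^*)^2=m^4d^{-1-\delta}$.
\end{proof}

\section{Amplification and the Fourier coefficients}

\subsection{Passing to multiples of the index}

Corollary \ref{recursion} weights $b(xm)$ by $x$, so it says little about small $x$. We recover these terms with the Hecke operators.

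\begin{lemma}\label{oldforms}
If $p$ is a prime and $p\nmid n$, then $\lambda(p)^2\,b(n)\ll p\,b(np)$.
\end{lemma}

\begin{proof}
We take the term of index $n$ in the definition of $\lambda(p)$. If a lattice $M$ in that sum contains $e_4$, then $p\mid x_2$ for all $x\in M$. In this case $F_M$ has period $1/p$ in $\tau'$, and $\phi_{M,n}=0$. The other $p^3+p^2$ lattices form the $\Gamma^J$-orbit of $M_0=L\,\mathrm{diag}(1,1,p,p)$. Hence
\[ p^{3/2}\lambda(p)\|\phi_n\|^2=(p^3+p^2)\,(\phi_{M_0,n},\phi_n). \]
Since $F_{M_0}(Z)=p^{-k}F(Z/p)$, we have $\|\phi_{M_0,n}\|^2=p^{-k}\|\phi_{np}\|^2=p^{-1}n^{k-1}b(np)$.

The form $\phi_{M_0,n}$ is fixed by the stabilizer $\Gamma'$ of $\Z e_1+p\Z e_3$ in $\SL_2(\Q)$. In the inner product, we may thus replace $\phi_n$ by the mean $\phi''$ of its translates $\phi_n|\gamma_i$, where $\gamma_0,\dots,\gamma_p$ represent $(\Gamma'\cap\SL_2(\Z))\backslash\Gamma'$. For $i\neq j$, the matrix $\gamma_i\gamma_j^{-1}$ has denominator $p$. Lemma \ref{herz} with $E=1$ gives $\|\phi''\|^2\leq4p^{-1}\|\phi_n\|^2$. Therefore $\lambda(p)^2\|\phi_n\|^2\ll p^2\|\phi_{M_0,n}\|^2$, which is the claim.
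\end{proof}

\begin{proposition}\label{amplify}
Let $0<\theta\leq1$. Suppose that $\sum_{x\leq X}x\,b(xh)\ll X^{2+\epsilon}$ for all $h\geq1$, all $X\geq h^\theta$ and all $\epsilon>0$. Then $(H_\theta)$ holds.
\end{proposition}

\begin{proof}
Given $h$ and $Y$, put $X=C(hY)^\epsilon(Y+h^\theta)$, where $C$ is large in terms of $F$ and $\epsilon$. Let $x\leq Y$. By \eqref{pnt}, the sum of $\lambda(p)^2/p$ over $X/2x<p\leq X/x$ is $\gg1/\log X$. By \eqref{ramanujan}, the primes dividing $xh$ contribute $O(X^{-1}Y\log(2hY))$ to this sum, so they may be omitted. Lemma \ref{oldforms} then gives
\[ b(xh)\ll\log X\sum_{X/2x<p\leq X/x}b(pxh). \]
We sum over $x\leq Y$. An integer $x'\in(X/2,X]$ has $O(\log X)$ representations as $px$, so
\[ \sum_{x\leq Y}b(xh)\ll\frac{(\log X)^2}{X}\sum_{x'\leq X}x'\,b(x'h)\ll X^{1+\epsilon}.\qedhere \]
\end{proof}

\subsection{The norms of the Fourier--Jacobi coefficients}

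\begin{proof}[Proof of Theorem \ref{main1}]
By the reductions in \S\ref{hecke}, it remains to prove $(H_{1/4})$. The first bound in Corollary \ref{recursion} and Proposition \ref{amplify} show that $(H_1)$ holds. The set of $\theta\in[1/4,1]$ for which $(H_\theta)$ holds is closed, because of the $\epsilon$ in the definition. Let $\theta$ be its least element, and suppose that $\theta>1/4$.

Put $\delta=\min(1/2,1-\theta)$. Then $(1-\delta)/2=\max(1/4,\theta/2)<\theta$. So for small $\eta>0$, the number
\[ \theta':=\max\big((1-\eta)\theta,\ \tfrac12(1-\delta)+\eta\big) \]
lies in $[1/4,\theta)$. Let $X\geq m^{\theta'}$ and $d\mid m$. If $d\leq m^{1-\eta}$, then $d^\theta X\leq X^2$. If $d>m^{1-\eta}$, then $m^2d^{-1-\delta}\leq m^{1-\delta+2\eta}\leq X^2$. Corollary \ref{recursion} thus gives $\sum_{x\leq X}x\,b(xm)\ll X^{2+\epsilon}$. By Proposition \ref{amplify}, $(H_{\theta'})$ holds, which contradicts the choice of $\theta$.
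\end{proof}

\begin{remark}
The following heuristic is not used above, but it explains the exponent. The refined Gan--Gross--Prasad identity for Fourier--Jacobi periods, studied explicitly in \cite{PPSS}, suggests that $b(p)$ is essentially a mean value of central values of degree ten $L$-functions. These are the twists of the standard $L$-function of $F$ by the $\asymp p$ newforms of weight $2k-2$ and level $p$, and they have conductor $p^5$. The bound $b(p)\ll p^{1/4+\epsilon}$ then says that the whole first moment is no larger than the convexity bound for one of its terms. From this point of view, a smaller exponent for prime index would contain a subconvexity theorem.
\end{remark}

\subsection{The Fourier coefficients}

We use the following inequality, in the form stated in the introduction of \cite{Assing}.

\begin{theorem}[{Kohnen \cite{Kohnen1,Kohnen2}}]\label{kohnen}
Let $\phi$ be a Jacobi cusp form of weight $k>2$ and index $m$ for $\Gamma^J$, with Fourier coefficients $c(l,l')$, and let $D=4ml-l'^2>0$. Then
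\[ c(l,l')\ll_{k,\epsilon}D^\epsilon\Big(1+\frac{m}{D^{1/2}}\Big)^{1/2}\Big(\frac Dm\Big)^{\frac{k-1}{2}}\|\phi\|. \]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main2}]
The number $|a(T)|$ depends only on the $\GL_2(\Z)$-class of $T$. We may thus assume that $T=\smat{l}{l'/2}{l'/2}{m}$ with $m=\min(T)$, and reduction theory gives $m\ll\det(T)^{1/2}$. Now $a(T)$ is a Fourier coefficient of $\phi_m$, with $D=4\det(T)$. By Theorems \ref{kohnen} and \ref{main1},
\[ a(T)\ll\det(T)^{\frac{k-1}{2}+\epsilon}\,b(m)^{1/2}\ll m^{1/8}\det(T)^{\frac{k-1}{2}+\epsilon}\ll\det(T)^{\frac k2-\frac7{16}+\epsilon}.\qedhere \]
\end{proof}

\end{document}
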